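\documentclass[a4paper,12pt]{article}
\usepackage[authoryear,round]{natbib}
\usepackage{amssymb,amsmath,amsthm,times,mathrsfs,fullpage}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\ve{\varepsilon}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\DeclareMathOperator{\STAB}{STAB}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{The stable set polytope of a random graph\\
has extension complexity $n^{\Theta(\log n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the exponent in the size of the smallest
linear program for the stable set polytope of a random graph under
the $\mathscr{G}_{n,p}$-model. For fixed $p$ this size is
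$n^{\Theta(\log n)}$, the scale of exhaustive search, even if the
program is tailored to the graph and has only to approximate the
optimum within a constant factor. Superpolynomial lower bounds were
previously known only for $p=o(1/\log n)$. We also prove that
semidefinite programs for this polytope have size
$n^{\Omega(\sqrt{\log n})}$. Both proofs truncate a binomial analogue
of the Poisson--Charlier expansion before it starts to diverge.
\end{abstract}

\section{Introduction}

Let $G$ be a graph on $V=\{1,\dots,n\}$. A set of pairwise
non-adjacent vertices is called \emph{independent} or \emph{stable},
and $\alpha(G)$ is the largest size of such a set. The convex hull of
the incidence vectors of the independent sets is the \emph{stable set
polytope} $\STAB(G)$. It encodes the maximum independent set problem
for all induced subgraphs at once:
\[
    \alpha(G[S])=\max_{x\in\STAB(G)}x(S),\qquad
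    x(S):=\sum_{v\in S}x_v\qquad(S\subseteq V).
\]

A polytope with many facets may be a projection of one with few. The
\emph{extension complexity} $\xc(Q)$ of a polyhedron $Q$ is the least
number of inequalities in a linear system whose solution set has $Q$
as an affine image. Similarly, $\xc_{\rm psd}(Q)$ is the least $N$
such that $Q$ is an affine image of an affine slice of the cone of
$N\times N$ positive semidefinite matrices. The study of lower bounds
goes back to \citet{Y}. \citet{FMPTW} constructed graphs with
$\xc(\STAB(G))=2^{\Omega(\sqrt n)}$, \citet{GJW} raised this to
$2^{\Omega(n/\log n)}$, and \citet{LRS} obtained a bound
$2^{n^{\Omega(1)}}$ for $\xc_{\rm psd}$. All these graphs are built for
the purpose. What happens for a typical graph?

One linear program is always available, with one nonnegative variable
for each independent set. Under the $\mathscr{G}_{n,p}$-model, with
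$q:=1-p$ and $\kappa:=1/q$, its expected size is
\begin{equation}\label{Jn}
    \sum_{j\ge0}\binom nj q^{\binom j2}
    =n^{(\frac12+o(1))\log_\kappa n}\qquad(p\text{ fixed}).
\end{equation}
\citet{BHRZ} observed that this sum obeys the same recurrence as the
expected cost of exhaustive search, and found precise asymptotics for
both. No algorithm with a smaller exponent is known; see \citet{LPPV}.
Lower bounds on the scale $n^{c\log n}$ are known for a class of
branching algorithms \citep{P} and for regular resolution
\citep{ABRLNR}, and logarithmically many rounds are needed in the
Lov\'asz--Schrijver and sum-of-squares hierarchies \citep{FK,BHKKMP}.
These results do not bound $\xc(\STAB(G))$. An extended formulation
may be found by unlimited computation on $G$, and may for example
contain the inequality $x(V)\le\alpha(G)$.

The extension complexity of $\STAB(G)$ for random $G$ was studied by
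\citet{BFP}. They proved superpolynomial lower bounds for $p$ between
$n^{-1}(\log n)^{6+\ve}$ and $o(1/\log n)$, by locating a subdivided
hard graph inside the random one. This leaves open the case of fixed
$p$, and with it the case of almost all graphs. There a prescribed
graph that is likely to occur as an induced subgraph has $O(\log n)$
vertices, hence $n^{O(1)}$ independent sets, so embedding cannot give
more than a polynomial. To our knowledge no superpolynomial bound was
known for any fixed $p$.

We settle this case by showing that, with high probability,
\begin{equation}\label{main}
    n^{(\frac4{25}-o(1))\log_\kappa n}\le\xc(\STAB(G))
    \le n^{(\frac12+o(1))\log_\kappa n}.
\end{equation}
The lower bound persists, with another constant, for approximation
within any fixed factor, and it extends to polynomially small $p$. For
semidefinite programs we prove
\[
    \xc_{\rm psd}(\STAB(G))\ge n^{\frac1{16}\sqrt{\log_\kappa n}}.
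\]

Our method resembles the de-Poissonization of \citet{BHRZ}. They
replace a rigid model by an independent one, expand the passage between
the two in the orthogonal polynomials of the independent model, and
prove that the first term of the expansion dominates. Their polynomials
are those of Charlier. In our setting the independent model is a set
$S$ containing each vertex with probability $\rho$, the rigid condition
is that $S$ contain a large independent set of $G$, and the polynomials
are those of Krawtchouk. We do not need their Laplace transform
analysis.

Informally, the scale $n^{c\log n}$ arises as follows. The squared norm
of the $j$th term of our expansion is roughly
\[
    \frac1{(\rho n)^jq^{\binom j2}},
\]
essentially the reciprocal of the $j$th term of \eqref{Jn} with $n$
replaced by $\rho n$. These norms decrease until $j$ is near
$\log_\kappa(\rho n)$, where they are of order $n^{-c\log n}$, and then
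grow again. The full expansion cannot be dominated by its first term,
because a typical $S$ contains no independent set of the prescribed
size. A small linear program, however, sees only the decreasing part,
and so behaves as if the set were there.

The ingredients have the following origins.
\begin{description}
\item[\qquad Truncation:] A truncated likelihood ratio is the
\emph{pseudo-calibration} of \citet{BHKKMP}. The closest precedent in
method is \citet{BR}, who used it against linear programs for random
constraint satisfaction problems, following \citet{CLRS} and
\citet{KMR}. Their programs do not depend on the random instance. Ours
depend on $G$, and we therefore expand in a second source of
randomness, the set $S$.
\item[\qquad Decomposition:] Splitting a measure into spread pieces
comes from \citet{GLMWZ} and \citet{KMR}; see also \citet{ALWZ}.
\item[\qquad Matrices:] Section~\ref{sec:sdp} adapts the
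degree-reduction argument of \citet{LRS}.
\end{description}

Section~\ref{sec:lp} treats linear programs and Section~\ref{sec:sdp}
semidefinite ones. We end with the questions that remain.

\medskip
\noindent\textbf{Notations.} We write $L:=\log_\kappa n$ and
$y_-:=\max\{-y,0\}$. The probability $p$ is always bounded away from
$1$, so $\kappa=O(1)$ and $L\to\infty$. ``With high probability'' refers
to $G$. Except in Section~\ref{sec:graph}, the symbols $\Prob$ and $\E$
refer to $S$, with $G$ fixed.

\section{Linear programs}\label{sec:lp}

\subsection{Preliminaries and main result}

For $\Gamma\ge1$, a polyhedron $Q\supseteq\STAB(G)$ is a
\emph{$\Gamma$-relaxation} if
\[
    \max_{x\in Q}x(S)\le\Gamma\alpha(G[S])\qquad\text{for all }S\subseteq V.
\]
Only unweighted objectives are tested, and $Q$ may depend on $G$ in any
way.

\begin{thm}\label{thm:lp}
Fix $\Gamma\ge1$ and $0<\ve<1$. There is $a>0$ such that, for
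$n^{-a}\le p\le1-\ve$, with high probability every $\Gamma$-relaxation
$Q$ satisfies
\[
    \xc(Q)\ge n^{(c_\Gamma-\ve)\log_\kappa n},\qquad
    c_\Gamma:=\frac4{(3\Gamma+2)^2}.
\]
\end{thm}

\begin{cor}
For fixed $p\in(0,1)$, the bounds \eqref{main} hold with high
probability. Moreover, there is an absolute constant $a>0$ such that,
for $n^{-a}\le p\le0.99$, with high probability
\[
    \log\xc(\STAB(G))=\Theta\bigl(p^{-1}(\log n)^2\bigr).
\]
\end{cor}
\begin{proof}
The lower bounds are the case $\Gamma=1$ of the theorem, since
$\log\kappa\asymp p$. The expected number of independent sets is at
most
\[
    \sum_{j\ge0}\frac{\kappa^{jL-j(j-1)/2}}{j!}
    \le e\kappa^{(L+1/2)^2/2}=O\bigl(n^{(L+1)/2}\bigr).
\]
Markov's inequality gives the upper bounds.
\end{proof}

\paragraph{Factorization.}
We recall the argument of \citet{Y}. Suppose that $Q\supseteq\STAB(G)$
is described with $N$ inequalities. Lift each independent set $I$ to a
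solution of the system. Let $f_i(I)\ge0$ be the slack of the $i$th
inequality at this solution, and let $f_0(I):=1$. If
$\max_{x\in Q}x(S)\le t$, then Farkas' lemma gives numbers $g_i(S)\ge0$
such that
\begin{equation}\label{fact}
    t-|I\cap S|=\sum_{0\le i\le N}f_i(I)g_i(S)\qquad\text{for all }I.
\end{equation}
Discard the $f_i$ that vanish identically and rescale the others to
have maximum $1$. All terms in \eqref{fact} are nonnegative, so we then
have $0\le f_i\le1$ and $0\le g_i\le t$.

\paragraph{The binomial model.}
Let $S$ contain each vertex independently with probability
$\rho\in(0,1)$, and put
\[
    \chi_v:=\frac{\mathbf 1_S(v)}\rho-1,\qquad
    \chi_T:=\prod_{v\in T}\chi_v,\qquad
    \tau_j(I):=\sum_{T\subseteq I,\ |T|=j}\chi_T.
\]
The $\chi_T$ form an orthogonal basis for the functions of $S$, with
$\E\chi_T^2\le\rho^{-|T|}$. The function $\tau_j(I)$ is a Krawtchouk
polynomial in $|I\cap S|$. For $0<\theta\le1$,
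\[
    \sum_{j\ge0}\theta^j\tau_j(I)=\prod_{v\in I}(1+\theta\chi_v)\ge0
\]
is the density of the law obtained by adding each vertex of $I$ to $S$
with probability $\theta$. We work with its truncation
\[
    \Lambda_I:=\sum_{0\le j\le D}\theta^j\tau_j(I),
\]
which takes both signs. For a measure $\lambda$ on subsets of $V$, write
\[
    \lambda[T]:=\sum_{I\supseteq T}\lambda(I),\qquad
    P_j^\lambda:=\sum_I\lambda(I)\tau_j(I)
    =\sum_{|T|=j}\lambda[T]\chi_T.
\]

We will multiply \eqref{fact} by $\Lambda_I$ and average over a random
independent set $I$. The left-hand side becomes negative
(Lemma~\ref{lem:first}), while each term on the right stays almost
nonnegative (Proposition~\ref{prop:transfer}). Hence there must be many
terms.

\subsection{Two properties of the random graph}\label{sec:graph}

The first property is a form of the second moment computation of
\citet{BE}.

\begin{lem}\label{lem:spread}
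Assume that $k\to\infty$, $k^3=o(n)$, $1\le h\le k$ and
$k+h\le2\log_\kappa(n/k^2)$. With high probability there is a
probability measure $\nu$ on the independent $k$-sets of $G$ such that
\begin{equation}\label{spread}
    \nu[T]\le\phi_j:=2k^3\left(\frac{k^2\kappa^{j/2}}n\right)^j
    \qquad(1\le|T|=j\le h).
\end{equation}
\end{lem}
\begin{proof}
Let $X$ count the independent $k$-sets and put $\mu:=\E X$. The expected
number of ordered pairs of such sets with exactly $i$ common vertices is
$\mu^2u_i$, where
\[
    u_i=\frac{\binom ki\binom{n-k}{k-i}}{\binom nk}\,\kappa^{\binom i2}
    \le w_i:=\left(\frac{k^2\kappa^{i/2}}n\right)^i.
\]
As a function of $i$, $\log w_i$ is a convex quadratic, symmetric about
$\log_\kappa(n/k^2)$. The assumption on $k+h$ thus gives $w_i\le w_j$
whenever $j\le h$ and $j\le i\le k$. Therefore
\[
    \sum_{i\ge j}u_i\le kw_j\qquad(1\le j\le h).
\]
In particular $\E X^2\le\mu^2(1+kw_1)=\mu^2(1+o(1))$, so $X/\mu\to1$ in
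probability.

Call an independent $k$-set \emph{crowded} if, for some $1\le j\le h$,
more than $k^3w_j\mu$ independent $k$-sets meet it in at least $j$
vertices. The expected number of crowded sets is at most
$h\mu/k^2=o(\mu)$. So with high probability at least $\mu/2$ sets are
not crowded, and we let $\nu$ be uniform on these. If a $j$-set $T$ lies
in one of them, it lies in at most $k^3w_j\mu$ of them. This proves
\eqref{spread}.
\end{proof}

\begin{lem}\label{lem:alpha}
Assume that $t_0:=\lceil2\log_\kappa(\rho n)\rceil\to\infty$. With high
probability, $G$ is such that $\alpha(G[S])\le t_0$ holds with
probability at least $\frac12$ over $S$.
\end{lem}
\begin{proof}
Let $j=t_0+1$. Over $G$ and $S$ together, the expected number of
independent $j$-subsets of $S$ is at most
$(\rho n\kappa^{-t_0/2})^j/j!\le1/j!=o(1)$. Apply Markov's inequality.
\end{proof}

\subsection{The first term dominates}

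Given $\nu$ and $t$, define
\[
    \Delta(S):=\sum_I\nu(I)\Lambda_I\,\bigl(t-|I\cap S|\bigr).
\]

\begin{lem}\label{lem:first}
Let $\nu$ be a probability measure on $k$-sets satisfying
\eqref{spread}, where $k\to\infty$ and $1\le D<h\le k$. If
\[
    0\le t\le\theta k-1\qquad\text{and}\qquad
    \rho n\ge k^9\kappa^{(D+1)/2},
\]
then $\Prob\bigl(\Delta(S)\le-\frac12\bigr)\to1$.
\end{lem}
\begin{proof}
The product $\mathbf 1_S(v)\chi_T$ equals
$\rho(\chi_T+\chi_{T\cup\{v\}})$ if $v\notin T$, and
$(1-\rho)(\chi_T+\chi_{T\setminus\{v\}})$ if $v\in T$. Summing over
$v\in I$ and over the $j$-subsets $T$ of $I$ gives
\[
    |I\cap S|\,\tau_j=\rho(j+1)\tau_{j+1}
    +\bigl(\rho(k-j)+(1-\rho)j\bigr)\tau_j
    +(1-\rho)(k-j+1)\tau_{j-1},
\]
where $\tau_j=\tau_j(I)$ and $\tau_{-1}=0$. It follows that
\[
    \Delta(S)=t-\rho k-\theta(1-\rho)k+\sum_{1\le j\le D+1}c_jP_j^\nu,
    \qquad|c_j|\le3k.
\]
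The constant term is at most $t-\theta k\le-1$. By orthogonality and
$\sum_{|T|=j}\nu[T]=\binom kj$,
\[
    \E(P_j^\nu)^2\le\phi_j\left(\frac k\rho\right)^j
    \le\left(\frac{2k^6\kappa^{j/2}}{\rho n}\right)^j
    \le\left(\frac2{k^3}\right)^j\qquad(1\le j\le D+1).
\]
Thus $\E\bigl|\sum_jc_jP_j^\nu\bigr|=O(k^{-1/2})$, and the lemma follows.
\end{proof}

\subsection{Transfer to arbitrary nonnegative weights}

We now replace $\nu$ by $f\nu$ for an arbitrary $f$ with $0\le f\le1$.
The first term need no longer dominate, but it does on each piece of a
suitable partition.

In this subsection, $0<\theta<1$, $\rho\ge2/n$, and the integers
$1\le r\le D$ and the number $0<\delta\le\frac14$ satisfy
\begin{equation}\label{delta}
    \left(\frac2{1-\theta}\right)^r\delta^{D-r}\le1.
\end{equation}
Put
\begin{equation}\label{MK}
    M:=2\lceil k\log n\rceil,\qquad K:=\frac{e^4kM}{\rho\delta^2}.
\end{equation}
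A probability measure $\lambda$ on sets of size at most $k$ is called
\emph{spread} if $\lambda[T]\le K^{-|T|}$ for all $|T|\le D$. We need
first a concentration estimate of the type of \citet{KV}.

\begin{lem}\label{lem:moment}
If $\lambda$ is spread, then with probability at least $1-2n^{-2k}$ we
have $|P_j^\lambda|\le\delta^j$ for all $1\le j\le D$.
\end{lem}
\begin{proof}
Expand $\E(P_j^\lambda)^M$ as a sum over sequences $T_1,\dots,T_M$ of
$j$-sets. Write $U_i:=T_1\cup\dots\cup T_i$, with $U_0:=\emptyset$, and
\[
    s:=\sum_{1\le i\le M}|T_i\cap U_{i-1}|=jM-|U_M|.
\]
We have $\E\chi_v=0$ and $\E|\chi_v|^c\le\rho^{1-c}$ for $c\ge2$. Hence
$\E\prod_i\chi_{T_i}$ vanishes unless every vertex of $U_M$ is covered
at least twice. In that case $s\ge jM/2$, and the expectation is at most
$\rho^{-s}$ in absolute value. With $y:=\rho Kk/M\ge1$ we get
\begin{equation}\label{mom}
    \E(P_j^\lambda)^M\le y^{-jM/2}\sum_{T_1,\dots,T_M}\
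    \prod_{1\le i\le M}\lambda[T_i]\,(y/\rho)^{|T_i\cap U_{i-1}|}.
\end{equation}
For $|W|\le j$, the sum of $\lambda[T]$ over the $j$-sets $T\supseteq W$
is at most $k^{j-|W|}\lambda[W]$. So for any set $U$ with $|U|\le jM$,
grouping by $W=T\cap U$ gives
\[
    \sum_{|T|=j}\lambda[T]\,(y/\rho)^{|T\cap U|}
    \le k^j\sum_{W\subseteq U}\left(\frac y{\rho Kk}\right)^{|W|}
    =k^j\left(1+\frac1M\right)^{|U|}\le(ek)^j.
\]
Summing \eqref{mom} over $T_M,T_{M-1},\dots,T_1$ in turn, we obtain
\[
    \E(P_j^\lambda)^M\le\left(\frac{e^2k^2}y\right)^{jM/2}
    =\left(\frac\delta e\right)^{jM}.
\]
Since $M$ is even, $\Prob(|P_j^\lambda|>\delta^j)\le e^{-jM}\le n^{-2kj}$.
Sum over $j$.
\end{proof}

\begin{lem}\label{lem:core}
Let $|R|\le r$, and let $\lambda$ be a spread measure on the
$(k-|R|)$-sets disjoint from $R$. Then
\[
    \E\Bigl(\sum_J\lambda(J)\Lambda_{R\cup J}\Bigr)_-\le2n^{-k}.
\]
\end{lem}
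\begin{proof}
Put $\Pi:=\prod_{v\in R}(1+\theta\chi_v)>0$ and $P_j:=P_j^\lambda$, so
that $P_0=1$. Splitting each subset of $R\cup J$ into its two parts, we
have
\[
    \sum_J\lambda(J)\Lambda_{R\cup J}
    =\Pi\sum_{0\le j\le D-r}\theta^jP_j
    +\sum_{T\subseteq R}\theta^{|T|}\chi_T
    \sum_{D-r<j\le D-|T|}\theta^jP_j.
\]
Each $\chi_v$ is either $-1$ or positive, so
\[
    \sum_{T\subseteq R}\theta^{|T|}|\chi_T|
    =\prod_{v\in R}(1+\theta|\chi_v|)
    \le\left(\frac2{1-\theta}\right)^r\Pi.
\]
On the event of Lemma~\ref{lem:moment}, it follows from \eqref{delta}
that
\[
    \sum_J\lambda(J)\Lambda_{R\cup J}
    \ge\Pi\left(1-\frac\delta{1-\delta}
    -\left(\frac2{1-\theta}\right)^r\frac{\delta^{D-r+1}}{1-\delta}\right)
    \ge\frac\Pi3>0.
\]
Off that event we use $|\Lambda_I|\le(2/\rho)^k\le n^k$.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $\nu$ be a probability measure on $k$-sets satisfying
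\eqref{spread} with $h=r+D$, and put
\[
    \eta:=\max_{r<s\le r+D}K^s\phi_s.
\]
For every function $f$ with $0\le f\le1$,
\[
    \E\Bigl(\sum_I\nu(I)f(I)\Lambda_I\Bigr)_-\le3^k\eta+2n^{-k}.
\]
\end{prop}
\begin{proof}
Start with $\lambda=f\nu$, and repeat the following step as long as the
total mass $\lambda[\emptyset]$ exceeds $\eta$. Among the sets $R$ with
\[
    |R|\le r+D,\qquad\lambda[R]\ge K^{-|R|}\lambda[\emptyset],
\]
which include the empty set, choose one of largest size. We must have
$|R|\le r$, for otherwise $\lambda[\emptyset]\le K^{|R|}\nu[R]\le\eta$.
If $T$ is disjoint from $R$ and $1\le|T|\le D$, the choice of $R$ gives
\[
    \lambda[R\cup T]<K^{-|R|-|T|}\lambda[\emptyset]\le K^{-|T|}\lambda[R].
\]
So the law of $I\setminus R$ under $\lambda$, conditioned on
$I\supseteq R$, is spread. Remove from $\lambda$ its restriction to
$\{I:I\supseteq R\}$.

The support shrinks at each step, so the process stops. It writes $f\nu$
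as a sum of pieces of total mass at most $1$, each covered by
Lemma~\ref{lem:core} after normalization, and a remainder of mass at
most $\eta$. For the remainder we use
\[
    \E|\Lambda_I|\le\prod_{v\in I}\E(1+|\chi_v|)\le3^k.
\]
The negative part is subadditive, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lp}}

\paragraph{Parameters.}
Fix $0<\xi<\frac14$, and put
\[
    \gamma:=\frac{3(1-2\xi)}{3\Gamma+2},\qquad
    a:=\frac{\min\{\xi,\gamma\}}{20},\qquad
    \rho:=n^{\gamma-1},\qquad
    \theta:=1-\xi,\qquad
    \delta:=(\xi/2)^{1/\xi},
\]
\[
    t:=\Gamma\lceil2\gamma L\rceil,\qquad
    k:=\left\lceil\frac{t+1}\theta\right\rceil,\qquad
    r:=\left\lfloor\frac{2\gamma L}3\right\rfloor,\qquad
    D:=r+\lceil\xi r\rceil,\qquad h:=r+D.
\]
Then \eqref{delta} holds, and $D<h\le k$ for large $n$. Since
$(2+\xi)(1-\xi)\le2$,
\[
    k+h\le\frac{2\gamma(\Gamma+\frac23)}{1-\xi}\,L+O(1)
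    \le2(1-\xi)L+O(1).
\]
As $L\le p^{-1}\log n$, we have $k\le n^{a+o(1)}$. Consequently
\[
    2\log_\kappa(n/k^2)\ge(2-4a-o(1))L\ge k+h,\qquad
    k^9\kappa^{(D+1)/2}\le n^{9a+(1+\xi)\gamma/3+o(1)}\le\rho n.
\]
The hypotheses of Lemmas~\ref{lem:spread}, \ref{lem:alpha} and
\ref{lem:first} are thus satisfied. Fix a graph $G$ with the properties
in the first two, and the corresponding measure $\nu$.

\paragraph{The size of $\eta$.}
By \eqref{MK}, $Kk^2\le n^{1-\gamma+5a}$ for large $n$. Writing
$s=\sigma L$, we get
\[
    K^s\phi_s\le2k^3\,n^{-\sigma(\gamma-\sigma/2-5a)L}.
\]
For $r<s\le r+D$, the number $\sigma$ lies between $\frac23\gamma$ and
$\frac23(2+\xi)\gamma+o(1)$. The concave function
$\sigma(\gamma-\sigma/2)$ equals $\frac49\gamma^2$ at both
$\frac23\gamma$ and $\frac43\gamma$, and
$\frac49\gamma^2=(1-2\xi)^2c_\Gamma$. Also $3^k=n^{o(L)}$ and
$k\ge2\gamma L$. Therefore
\begin{equation}\label{eta}
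    3^k\eta+2n^{-k}\le n^{-(c_\Gamma-O(\xi))L}
\end{equation}
for large $n$, with an absolute implied constant.

\paragraph{Conclusion.}
Let $Q$ be a $\Gamma$-relaxation described with $N$ inequalities. By
Lemmas~\ref{lem:alpha} and \ref{lem:first}, with probability at least
$\frac14$ the set $S$ satisfies both $\max_{x\in Q}x(S)\le t$ and
$\Delta(S)\le-\frac12$. For such $S$, the factorization \eqref{fact}
gives
\[
    \frac12\le-\Delta(S)
    =-\sum_ig_i(S)\sum_I\nu(I)f_i(I)\Lambda_I
    \le t\sum_i\Bigl(\sum_I\nu(I)f_i(I)\Lambda_I\Bigr)_-.
\]
The last expression is defined and nonnegative for every $S$. Taking
expectations and applying Proposition~\ref{prop:transfer}, we obtain
\[
    \frac18\le t(N+1)\bigl(3^k\eta+2n^{-k}\bigr).
\]
By \eqref{eta}, the theorem follows on choosing $\xi$ small in terms of
$\ve$. \qed

\section{Semidefinite programs}\label{sec:sdp}

The decomposition used for Proposition~\ref{prop:transfer} is not
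available for matrix weights. We replace it by an estimate for the
smallest eigenvalue, which allows only a shorter expansion.

\begin{thm}\label{thm:sdp}
For fixed $p\in(0,1)$, with high probability
\[
    \xc_{\rm psd}(\STAB(G))\ge n^{\frac1{16}\sqrt{\log_\kappa n}}.
\]
\end{thm}

\subsection{Parameters and factorization}

We now take
\[
    d:=\bigl\lfloor\sqrt L/5\bigr\rfloor,\quad D:=2d,\quad h:=D+1,\quad
    \rho:=\kappa^{-D},\quad\theta:=1,\quad
    t:=\lceil2L-2D\rceil,\quad k:=t+1.
\]
Then $k+h\le2L-D+3\le2\log_\kappa(n/k^2)$ for large $n$, and
$\kappa^D=n^{o(1)}$. So Lemmas~\ref{lem:spread}, \ref{lem:alpha} and
\ref{lem:first} apply again, with $t_0=t$, and we fix $G$ and $\nu$
accordingly. Since $D^2\le4L/25$,
\begin{equation}\label{sup}
    |\Lambda_I|\le\sum_{0\le j\le D}(k/\rho)^j\le2k^D\kappa^{D^2}
    \le m:=n^{1/5}.
\end{equation}

We use the factorization theorem of \citet{GPT} and \citet{FMPTW} in the
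following form. For a polytope $Q$, there are positive semidefinite
matrices of order $N\le\xc_{\rm psd}(Q)+1$, one for each vertex and one
for each valid linear inequality, such that the slack of an inequality
at a vertex is the trace of the product of their matrices. Thus
\begin{equation}\label{psd}
    t-|I\cap S|=\tr\bigl(A(I)B(S)\bigr)
    \qquad\text{whenever }\alpha(G[S])\le t.
\end{equation}
Here and below $I$ ranges over the support of $\nu$. The next lemma is a
variant of the rescalings of \citet{BDP} and \citet{LRS}.

\begin{lem}\label{lem:scale}
Without increasing $N$, we may assume that
\[
    \sum_I\nu(I)A(I)\preceq\Id,\qquad\tr A(I)\le N,\qquad\tr B(S)\le2t.
\]
\end{lem}
\begin{proof}
Compress all matrices to the range of $\sum_IA(I)$, so that this sum is
positive definite. Choose a probability measure $\pi$ maximizing the
determinant of
\[
    C:=\sum_I\bigl(\nu(I)+\pi(I)\bigr)A(I).
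\]
Replacing $A(I)$ by $C^{-1/2}A(I)C^{-1/2}$ and $B(S)$ by
$C^{1/2}B(S)C^{1/2}$ preserves \eqref{psd} and makes $C=\Id$. This gives
the first claim. The derivative of the determinant as $\pi$ moves
towards the point mass at $I$ is nonpositive, so
$\tr A(I)\le\sum_J\pi(J)\tr A(J)\le N$. Finally,
$\tr B(S)=\tr(CB(S))\le2t$ by \eqref{psd}.
\end{proof}

Define, for every $S$, the symmetric matrix
\[
    H:=\sum_I\nu(I)\Lambda_IA(I).
\]
Its eigenvalues lie in $[-m,m]$, by \eqref{sup} and
Lemma~\ref{lem:scale}. The \emph{degree} of a function of $S$ is the
largest $|T|$ occurring in its expansion in the $\chi_T$. Degrees are
subadditive under products, and $H$ has degree at most $D$.

\subsection{The smallest eigenvalue}

\begin{lem}\label{lem:square}
If $Y$ is a function of $S$ of degree at most $\ell$ whose values are
symmetric matrices, then
\[
    \E\tr(HY^2)\ge-2mN\bigl(\ell^{d+1}\phi_{d+1}\bigr)^{1/2}\,\E\tr Y^2.
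\]
\end{lem}
\begin{proof}
Write $Y=\sum_TY_T\chi_T$ and $\|Y\|^2:=\E\tr Y^2$. For a given $I$, let
$Y_I'$ collect the terms with $|T\cap I|\le d$, and let
$Y_I'':=Y-Y_I'$. The expansion of $(Y_I')^2$ involves only sets $T$ with
$|T\cap I|\le2d=D$. By orthogonality, the truncation in $\Lambda_I$ has
no effect on it:
\[
    \E\,\Lambda_I\tr\bigl(A(I)(Y_I')^2\bigr)
    =\E\prod_{v\in I}(1+\chi_v)\tr\bigl(A(I)(Y_I')^2\bigr)\ge0.
\]
We have $Y^2-(Y_I')^2=YY_I''+Y_I''Y_I'$ and $\|Y_I'\|\le\|Y\|$, and the
operator norm of $A(I)$ is at most $N$. The Cauchy--Schwarz inequality
and \eqref{sup} therefore give
\[
    \E\,\Lambda_I\tr\bigl(A(I)Y^2\bigr)\ge-2mN\,\|Y\|\,\|Y_I''\|.
\]
For $|T|\le\ell$, the $\nu$-probability that $|T\cap I|>d$ is at most
$\ell^{d+1}\phi_{d+1}$, by \eqref{spread}. Hence
\[
    \sum_I\nu(I)\|Y_I''\|^2\le\ell^{d+1}\phi_{d+1}\|Y\|^2.
\]
Averaging over $I$ and using Cauchy--Schwarz once more proves the lemma.
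\end{proof}

\begin{prop}\label{prop:eigen}
Let $\omega:=1/(16t)$. If $N\le n^{d/3}$, then
$\Prob(H\succeq-2\omega\Id)\to1$.
\end{prop}
\begin{proof}
Take $b:=\lceil n^{1/4}\rceil$ and $Y:=(\Id-H/m)^b$, which has degree at
most $\ell:=bD=n^{1/4+o(1)}$. Since $\phi_{d+1}=n^{-(1-o(1))d}$ and
$d\to\infty$,
\[
    2mN\bigl(\ell^{d+1}\phi_{d+1}\bigr)^{1/2}
    \le n^{(\frac13-\frac38+o(1))d}\le\omega
\]
for large $n$. Let $z_1,z_2,\dots$ be the eigenvalues of $H$.
Lemma~\ref{lem:square} gives
\[
    \E\sum_i(z_i+\omega)(1-z_i/m)^{2b}\ge0.
\]
Every term of the sum is at most $2m(1+\omega/m)^{2b}$, and a term with
$z_i\le-2\omega$ is at most $-\omega(1+2\omega/m)^{2b}$. Therefore
\[
    \Prob\Bigl(\min_iz_i\le-2\omega\Bigr)
    \le\frac{2mN}\omega\left(\frac{1+\omega/m}{1+2\omega/m}\right)^{2b}
    \le\frac{2mN}\omega\,e^{-b\omega/m}.
\]
This tends to $0$, because $b\omega/m=n^{1/20-o(1)}$ while
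$\log N=O((\log n)^{3/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
Suppose that $N\le n^{d/3}$. By Lemmas~\ref{lem:alpha} and
\ref{lem:first} and Proposition~\ref{prop:eigen}, some set $S$ satisfies
$\alpha(G[S])\le t$, $\Delta(S)\le-\frac12$ and $H\succeq-2\omega\Id$.
By \eqref{psd} and Lemma~\ref{lem:scale},
\[
    -\tfrac12\ge\Delta(S)=\tr\bigl(HB(S)\bigr)\ge-4\omega t=-\tfrac14,
\]
a contradiction. Thus $\xc_{\rm psd}(\STAB(G))+1>n^{d/3}$, and
$d/3\ge\sqrt L/15-\frac13$.
\end{proof}

\section*{Concluding remarks}

By complementation, the results for fixed $p$ hold also for the clique
polytope. The graph entered the lower bounds only through
Lemmas~\ref{lem:spread} and \ref{lem:alpha}. The proofs therefore apply
to any family of sets that carries a measure satisfying \eqref{spread}
and whose members all have small intersection with a typical binomial
subset.

Three questions are not settled here.
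\begin{itemize}
\item[--] The constant: \eqref{main} leaves a gap between $\frac4{25}$
and $\frac12$. We do not know whether the list of all independent sets
is an optimal formulation to first order in the exponent.
\item[--] Semidefinite programs: the exponent of $n$ lies between the
orders $\sqrt{\log n}$ and $\log n$. Our argument stops at the former
because the factor $\kappa^{D^2}$ in \eqref{sup} enters the degree of
$Y$.
\item[--] Sparse graphs: Lemma~\ref{lem:moment} requires $\rho K$ to
exceed a power of $k$, which restricts us to $p\ge n^{-a}$. In
particular we obtain nothing for graphs of bounded average degree.
\end{itemize}

\end{document}
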